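\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,booktabs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\HD}{\mathscr H}
\newcommand{\F}{\mathscr F}
\newcommand{\bq}{\mathbf q}
\newcommand{\one}{\mathbf 1}
\newcommand{\Lap}{\mathcal L}
\newcommand{\Ree}{\operatorname{Re}}
\newcommand{\Imm}{\operatorname{Im}}
\newcommand{\half}{\tfrac12}

\title[The local trace problem]{The Local Trace Problem for Hardy Spaces of Dirichlet Series}
\author{Claude}
\date{Autonomous unpublished manuscript}

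\begin{document}

\begin{abstract}
For $2<p<\infty$ we describe the analytic functions that agree with a Dirichlet series in $\HD^p$ near a segment of the line $\Ree s=1/2$, up to a function analytic across the segment. The description is an explicit size condition on the derivative, given by dyadic mixed norms whose exponent decreases from $p$ to $2$ with the scale. The condition is necessary with no loss and sufficient with a small loss. For any given function it decides the question at every exponent $p>2$ except possibly one. The local embedding theorem is a consequence of the necessity.

We also find the critical density for interpolation. A bounded separated sequence is interpolating for $\HD^p$ if its upper density is less than $\log(p/2)/(p/2-1)$, and it is not interpolating if the density is greater. For $p=4$ the critical density is $\log 2$.
\end{abstract}

\maketitle

\section{Introduction and main results}

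\subsection{Hardy spaces of Dirichlet series and the local trace problem}

Give each prime $r$ its own variable $z_r$, and let $z(m)$ be the completely multiplicative function with $z(r)=z_r$. A Dirichlet polynomial $f(s)=\sum a_mm^{-s}$ then corresponds to the polynomial $F(z)=\sum a_mz(m)$, its Bohr lift. The space $\HD^p$ is the completion of the Dirichlet polynomials in the norm $\|f\|_p=\|F\|_{L^p(\T^\infty)}$; see \cite{Bay,HLS}. Its elements are analytic in $\C_{1/2}=\{s=\sigma+it:\sigma>1/2\}$ and satisfy $|f(s)|\le\zeta(2\sigma)^{1/p}\|f\|_p$.

The basic fact about their boundary behavior is the local embedding
\begin{equation}\label{eq:LEP}
 \sup_{\theta\in\R}\int_\theta^{\theta+1}|f(\half+it)|^p\,dt\le C_p\|f\|_p^p .
\end{equation}
It holds for $p=2$ \cite{HLS} and fails for $p<2$ by Harper's work \cite{Har}. Chen, Fang, Guo, Hou, Shao, and Zhou \cite{CFG} recently proved it for all $p>2$, and Andersson and Brevig \cite{AB} then found a short proof.

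By \eqref{eq:LEP}, an element of $\HD^p$ is locally a classical $H^p$ function. One would like to know which $H^p$ functions arise in this way.

\begin{definition}
Let $g$ be analytic in $\C_{1/2}$ and let $J\subset\R$ be a bounded open interval. We call $g$ a \emph{trace of $\HD^p$ on $J$} if, for each open interval $J'\Subset J$, there is $f\in\HD^p$ such that $f-g$ continues analytically across $\half+iJ'$.
\end{definition}

For $p=2$ the local theory is complete. Olsen and Saksman \cite{OSa} showed that every function in $H^2(\C_{1/2})$ is a trace. The bounded interpolating sequences \cite{OSe} and the bounded zero sequences \cite{Seip} of $\HD^2$ are the classical ones. The interpolation theorem passes to $p=2/j$ by taking powers \cite[Section~2.4]{BBSS}, and Saksman and Seip asked what happens at other exponents \cite[Section~2]{SS}. For $p>2$, Seip \cite{Seip} obtained partial results on zeros from Hilbert spaces contained in $\HD^p$.

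We show that for $p>2$ both the traces and the interpolating sequences obey non-classical laws, and we identify these laws.

\subsection{Main theorems and interpretation}

Fix $2<p<\infty$. For $2\le q\le p$, write $1/q$ as an arithmetic mean of $1/p$ and $1/2$, and let $\tau(q)$ be the corresponding geometric mean:
\begin{equation}\label{eq:tau}
 \frac1q=\frac{1-\omega}p+\frac\omega2,\qquad
 \tau(q)=\Big(\frac1p\Big)^{1-\omega}\Big(\frac12\Big)^{\omega},\qquad
 \gamma(q)=\frac1q-\tau(q).
\end{equation}
Thus $\gamma(2)=\gamma(p)=0$, and $\gamma>0$ in between.

Let $\Sigma_n=\{0,1\}^n$, and put $t_x=\sum_jx_j2^{-j}$ for $x\in\Sigma_n$. A \emph{profile} is a sequence $\bq$ with $p\ge q_1\ge\dots\ge q_n\ge2$. For $c\colon\Sigma_n\to\C$, define $\|c\|_{\bq}$ by taking the $\ell^{q_n}$ norm in $x_n$, then the $\ell^{q_{n-1}}$ norm in $x_{n-1}$, and so on, always with counting measure. Set
\begin{equation}\label{eq:X}
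 \|c\|_{X_n}=\sup_{\bq}\,2^{-\tau(q_1)-\dots-\tau(q_n)}\|c\|_{\bq}.
\end{equation}
We apply this norm to the derivative of $g$ on the boxes
\[
 Q_n(\theta)=\{\sigma+it:\ 2^{-n}\le\sigma-\half\le2^{1-n},\ \theta\le t\le\theta+2^{-n}\}.
\]
With $\sup\varnothing=0$, let
\[
 c_{n,\theta}(x)=2^{-n}\sup\{|g'(s)|:s\in Q_n(\theta+t_x),\ \Imm s\in J\},\qquad
 [g]_{n,J}=\sup_{\theta\in\R}\|c_{n,\theta}\|_{X_n}.
\]

\begin{theorem}[Local trace theorem]\label{thm:trace}
For each $2<p<\infty$ there is $C_p<\infty$ with the following properties.
\begin{enumerate}
\item[(a)] Every $f\in\HD^p$ satisfies $\sum_{n\ge1}[f]_{n,\R}^p\le C_p\|f\|_p^p$.
\item[(b)] If $g$ is analytic in $\C_{1/2}$, $J$ is a bounded open interval, and
\[
 \sum_{n\ge1}\exp\big(C_p\sqrt{n\log n}\big)\,[g]_{n,J}<\infty,
\]
then $g$ is a trace of $\HD^p$ on $J$.
\end{enumerate}
\end{theorem}

Any decrease of $p$ absorbs the loss in (b). So the theorem determines the range of exponents for which a given function is a trace, apart from its endpoint.

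\begin{corollary}\label{cor:range}
Let $2<p<\infty$, and consider the condition that $\sup_n[g]_{n,J'}<\infty$ for every $J'\Subset J$. It holds if $g$ is a trace of $\HD^p$ on $J$. Conversely, it implies that $g$ is a trace of $\HD^{p_1}$ on $J$ for every $p_1<p$.
\end{corollary}

If the sums in $\|c\|_{\bq}$ are replaced by averages, the weight in \eqref{eq:X} becomes $2^{\gamma(q_1)+\dots+\gamma(q_n)}$. Part (a) therefore says that $f$ gains $\gamma(q)$ derivatives at each scale where its size is measured in $L^q$. This is stronger than \eqref{eq:LEP}; see Section~\ref{sec:conseq}. Part (b) says that these gains are essentially the only constraints on $f$.

For example, the constant function $1$ has norm $2^{n\max\gamma}$ in $X_n$. When $p=4$,
\[
 4\max\gamma=1-\frac{1+\log\log2}{\log2}=0.086\ldots,
\]
the exponent of the multiplication table problem. De la Bret\`eche, Munsch, and Tenenbaum \cite{BMT} found the same exponent when minimizing the multiplicative energy of nonnegative weights.

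We turn to interpolation. Let $S=(s_\nu)$ be a bounded sequence of distinct points $s_\nu=\half+\delta_\nu+i\theta_\nu$ in $\C_{1/2}$. It is \emph{interpolating for $\HD^p$} if $f\mapsto(f(s_\nu))$ maps $\HD^p$ onto the space $\ell^p_S$ with norm $(\sum\delta_\nu|c_\nu|^p)^{1/p}$. It is \emph{separated} if $\inf_{\mu\ne\nu}|s_\mu-s_\nu|/\delta_\nu>0$. The \emph{level} of $s_\nu$ is the integer $n$ with $2^{-n}\le\delta_\nu<2^{1-n}$. For integers $u\ge0$ put
\[
 \mathcal N_S(u)=\sup_{n>u}\,\sup_{\theta\in\R}\#\{\nu:s_\nu\text{ has level }n,\ \theta\le\theta_\nu<\theta+2^{u-n}\},
\]
and define the \emph{upper density}
\[
 D(S)=\limsup_{u\to\infty}u^{-1}\log_2\big(1+\mathcal N_S(u)\big).
\]
A separated sequence has $0\le D(S)\le1$.

\begin{theorem}[Critical density]\label{thm:interp}
Let $2<p<\infty$, let $S$ be bounded, and put
\[
 \kappa_p=\frac{\log(p/2)}{p/2-1}.
\]
If $S$ is separated and $D(S)<\kappa_p$, then $S$ is interpolating for $\HD^p$. If $S$ is interpolating for $\HD^p$, then $S$ is separated and $D(S)\le\kappa_p$.
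\end{theorem}

The function $\kappa_p$ decreases strictly from $1$ to $0$. Hence, for each bounded sequence, the interpolation problem is settled at all $p>2$ with at most one exception. In particular, a bounded separated sequence is interpolating for some $p>2$ exactly when $D(S)<1$, and for all $2<p<\infty$ exactly when $D(S)=0$.

We do not decide the endpoint in Corollary~\ref{cor:range} or the case $D(S)=\kappa_p$, and we do not treat $p<2$.

\subsection{Proof structure and main ideas}

\emph{(1) The upper bound.} We sort the integers by their largest prime factor and sample at the logarithms of primes, as in \cite{CFG}. One prime supplies orthogonality, and the remaining factor is estimated pointwise. Andersson and Brevig \cite{AB} make a similar separation. These tools control the profiles $(p,\dots,p,2,\dots,2)$, for which there is no gain. The new step is to interpolate between these profiles while multiplying each band of prime variables by an outer function of the interpolation parameter. This replaces the arithmetic mean in \eqref{eq:tau} by the geometric mean.

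\emph{(2) From wave packets to Dirichlet series.} A wave packet of frequency about $2^n$ can be reproduced by integers $mr$, with $r$ a large prime. The weight on $m$ is an almost arbitrary short Dirichlet polynomial $E$ with $E(\half)=1$. The norm of the result is controlled by a moment of a sum of translates of $|E|^2$, much as in Harper's conditioning argument \cite{Har}.

\emph{(3) Choosing the weight.} We prescribe the number of prime factors of $m$ in each of many ranges. Restrictions of this kind are familiar from the multiplication table problem and from \cite{BMT}. We bound the moment by passing to Gaussian processes with finite range of dependence. When the numbers of prime factors are optimized, the dual problem is precisely the supremum over profiles in \eqref{eq:X}.

\emph{(4) Interpolation.} Here no loss can be afforded. We let the numbers of prime factors follow Poisson laws and discard their tails. The constant $\kappa_p$ is the derivative of $\tau$ with respect to $1/q$ at $q=p$.

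\subsection{Organization of the paper}

Section~\ref{sec:prelim} collects the tools. Sections~\ref{sec:eval}--\ref{sec:lift} prove the estimates at a single scale. Theorem~\ref{thm:trace} and its consequences are deduced in Section~\ref{sec:main}, and Theorem~\ref{thm:interp} in Section~\ref{sec:interp}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions and standard estimates}

Throughout, $k=p/2>1$, the letter $r$ denotes a prime, and constants may depend on $p$. We regard $\T^\infty$ as a probability space and put $\F_m=\sigma(z_r:\log r\le2^m)$. For $x\in\Sigma_n$ and $y\in\Sigma_m$, we write $x\succeq y$ if $x$ begins with $y$.

We use the estimates of Mertens (with the error term from the prime number theorem) and Chebyshev \cite{MV}:
\begin{equation}\label{eq:mertens}
 \sum_{\log r\le y}\frac1r=\log y+c_0+O(y^{-2})\quad(y\ge1),\qquad
 \sum_{y<\log r\le y+1}\frac1r\lesssim\frac1{1+y}\quad(y\ge0).
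\end{equation}
By Ingham's theorem \cite{Ing}, the interval $[a^3,(a+1)^3)$ contains $\asymp a^2/\log a$ primes for all integers $a\ge a_0$.

For an analytic polynomial $G$, a point $w$ of the polydisc, and $q\in\{2,p\}$, the Cole--Gamelin estimate \cite{CG} is
\begin{equation}\label{eq:CG}
 \|G(w)\|^q\le\prod_r(1-|w_r|^2)^{-1}\;\E\|G\|^q,
\end{equation}
with the product over the variables of $G$. It also holds when $G$ takes values in a Hilbert space. Indeed, $\|h\|^q$ is a constant multiple of the mean of $|\langle h,\Gamma\rangle|^q$ over a Gaussian vector $\Gamma$.

Every analytic polynomial can be written as $F=F(0)+\sum_rz_rF_r$, where $F_r$ involves only primes $\le r$. The summands are martingale differences, so Burkholder's inequality \cite{Bur} gives
\begin{equation}\label{eq:Burk}
 \|F-F(0)\|_p^2\asymp\Big\|\sum_r|F_r|^2\Big\|_k .
\end{equation}

\subsection{The mixed norms}

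The norm of $X_n$ is monotone in $|c|$. Since $1/p\le\tau(q)\le1/q\le1/2$, we have $\|c\|_{X_n}\le2^{n/2}\max|c|$. For $j\le n$, write $x=(x',x'')\in\Sigma_j\times\Sigma_{n-j}$. Then
\begin{equation}\label{eq:levels}
 2^{-(n-j)/2}\|c(\cdot,0)\|_{X_j}\le\|c\|_{X_n}\le2^{(n-j)(1-1/p)}\max_{x''}\|c(\cdot,x'')\|_{X_j}.
\end{equation}
For the first inequality, extend a profile by twos. For the second, use the triangle inequality over $x''$.

\subsection{Sampling at primes and summation over scales}

The first lemma is a form of \cite[Lemma~7.3]{CFG}.

\begin{lemma}[Prime sampling]\label{lem:sampling}
For $n\ge1$, $A\ge1$, and complex numbers $(u_x)_{x\in\Sigma_n}$,
\[
 \sum_{2^{n-2}<\log r\le A2^n}\frac1r\Big|\sum_xu_xr^{it_x}\Big|^2\le C_A\sum_x|u_x|^2 .
\]
\end{lemma}

\begin{proof}
Let $V(\xi)=\sum u_xe^{it_x\xi}$. On a unit interval, $\sup|V|^2\le\int(2|V|^2+|V'|^2)$. By \eqref{eq:mertens}, the left side is therefore $\lesssim2^{-n}\int_0^{A2^n+1}(|V|^2+|V'|^2)$. Apply Parseval's identity on $O(A)$ periods of length $2\pi2^n$.
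\end{proof}

The second lemma uses a standard argument of Garsia \cite{Gs}.

\begin{lemma}[Summation over scales]\label{lem:sum}
Let $1<u<\infty$ and $\eta>0$. Let $Y_n\ge0$ be adapted to a filtration $(\mathscr G_n)_{n\ge1}$, and suppose that $\|\E(Y_n\mid\mathscr G_m)\|_u\le2^{-\eta(n-m)}e_n$ for $1\le m\le n$. Then $\|\sum Y_n\|_u\le C_{u,\eta}\|e\|_{\ell^u}$.
\end{lemma}

\begin{proof}
We may assume that the sum $W=\sum Y_n$ has finitely many terms. Put $W_n=\sum_{m\le n}Y_m$ and $R_m=\sum_{n\ge m}\E(Y_n\mid\mathscr G_m)$. Then
\[
 \E W^u\le u\sum_n\E\,Y_nW_n^{u-1}
 =u\sum_m\E\,(W_m^{u-1}-W_{m-1}^{u-1})R_m\le u\,\E\,W^{u-1}\sup_mR_m .
\]
Thus $\|W\|_u\le u(\sum_m\|R_m\|_u^u)^{1/u}$. Young's convolution inequality finishes the proof.
\end{proof}

\section{Evaluation along the binary tree}\label{sec:eval}

This section contains the source of the gain $\gamma$. Let $\mathcal I_1=\{r:\log r\le2\}$ and $\mathcal I_j=\{r:2^{j-1}<\log r\le2^j\}$ for $j\ge2$. Write $w(s)=(r^{-s})_r$.

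\begin{proposition}[Mixed-norm evaluation]\label{prop:eval}
Let $G_x$, $x\in\Sigma_n$, be analytic polynomials in the variables $z_r$ with $\log r\le2^n$. Let $\Ree s_0\ge\half-2^{-n-2}$, and put $c(x)=G_x(w(s_0+it_x))$. Then
\[
 \|c\|_{X_n}\le C\Big\|\Big(\sum_x|G_x|^2\Big)^{1/2}\Big\|_p .
\]
\end{proposition}

\begin{proof}
Normalize the norm on the right to be $1$. Fix $j_0\ge4$ such that $kr^{-1/2}\le1/2$ whenever $\log r>2^{j_0}$. For $n\le j_0$ the assertion follows from \eqref{eq:CG}, so let $n>j_0$.

\emph{Step 1: an endpoint estimate with dilations.} Let $a_1,\dots,a_n\in\C$ satisfy $|a_j|^2\le k$, with $a_j=1$ for $j\le j_0$. Let $aw(s)$ be the point with coordinates $a_jr^{-s}$, $r\in\mathcal I_j$. We claim that, for $j_0\le m\le n$,
\begin{equation}\label{eq:endpoint}
 \Big(\sum_{y\in\Sigma_m}\Big(\sum_{x\succeq y}|G_x(aw(s_0+it_x))|^2\Big)^{p/2}\Big)^{1/p}
 \le C\,2^{\frac1p\sum_{j\le m}|a_j|^2+\frac12\sum_{j>m}|a_j|^2}.
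\end{equation}

If $\sigma\ge\half-3\cdot2^{-m}$ and $j\le m$, then \eqref{eq:mertens} gives
\begin{equation}\label{eq:euler}
 \prod_{r\in\mathcal I_j}(1-|a_j|^2r^{-2\sigma})^{-1}\le2^{|a_j|^2}\exp\big(C2^{-j}+C2^{j-m}\big).
\end{equation}
The product of the error factors over $j\le m$ is bounded.

Split $z=(z',z'')$ at $\log r=2^m$. Apply \eqref{eq:CG} in $z''$ with exponent $2$, and \eqref{eq:euler} with $n$ in place of $m$. With $s_x=s_0+it_x$, this yields
\[
 |G_x(aw(s_x))|^2\le C2^{\sum_{j>m}|a_j|^2}\,\|G_x((aw(s_x))',\cdot)\|_2^2 .
\]
For $y\in\Sigma_m$, consider the Hilbert-space-valued polynomial $\mathbf G_y(z')=(G_x(z',\cdot))_{x\succeq y}$. The points $s_x$ with $x\succeq y$ lie within $2^{-m}$ of $s_y=s_0+it_y$. Each function $s\mapsto\|G_x((aw(s))',\cdot)\|_2^2$ is subharmonic, so its value at $s_x$ is at most three times its mean over the circle $|s-s_y|=2^{1-m}$. Summing over $x\succeq y$ gives
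\[
 \sum_{x\succeq y}\|G_x((aw(s_x))',\cdot)\|_2^2\le3\max_{|s-s_y|=2^{1-m}}\|\mathbf G_y((aw(s))')\|^2 .
\]
On this circle, \eqref{eq:CG} and \eqref{eq:euler} show that
\[
 \|\mathbf G_y((aw(s))')\|^p\le C2^{\sum_{j\le m}|a_j|^2}\,\E\|\mathbf G_y\|^p .
\]
Finally, $\sum_y\|\mathbf G_y\|^2=\E(\sum_x|G_x|^2\mid\F_m)$. Since $p\ge2$, it follows that $\sum_y\E\|\mathbf G_y\|^p\le1$. This proves \eqref{eq:endpoint}.

\emph{Step 2: outer functions.} Let $\bq$ be a profile, and let $\omega_1\le\dots\le\omega_n$ be the corresponding parameters in \eqref{eq:tau}. At the cost of a bounded factor, we may assume that $q_j=p$ for $j\le j_0$.

Choose arcs $\Gamma_1\subset\dots\subset\Gamma_n$ of the unit circle with normalized lengths $\omega_j$. Let $\Omega_j$ be the analytic function in the unit disc whose real part is the Poisson integral of $\one_{\Gamma_j}$, with $\Omega_j(0)=\omega_j$. Put
\[
 a_j(\zeta)=k^{(\omega_j-\Omega_j(\zeta))/2}.
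\]
Then $a_j(0)=1$, $|a_j|^2\le k$, and $a_j\equiv1$ for $j\le j_0$. Since $\tau(q_j)=k^{\omega_j}/p$, the boundary values satisfy
\begin{equation}\label{eq:outer}
 \frac{|a_j|^2}p=\tau(q_j)\ \text{ off }\Gamma_j,\qquad
 \frac{|a_j|^2}2=\tau(q_j)\ \text{ on }\Gamma_j .
\end{equation}

\emph{Step 3: interpolation.} The dual family is the usual one for mixed norms \cite{BP}. Choose $d\colon\Sigma_n\to\C$ of norm one for the conjugate exponents $q_j'$, with $\sum c(x)d(x)=\|c\|_{\bq}$. Let $d_j(x_1,\dots,x_j)$ be the mixed norm of $d$ in the remaining variables. Put $\mu_j=(d_j/d_{j-1})^{q_j'}$, with $\mu_j=1/2$ where $d_{j-1}=0$. Then $\sum_{x_j}\mu_j=1$ and $|d|=\prod_j\mu_j^{1/q_j'}$. Define
\[
 d_\zeta=\frac d{|d|}\prod_j\mu_j^{(1-\Omega_j(\zeta))/p'+\Omega_j(\zeta)/2},\qquad
 \Phi(\zeta)=\sum_xd_\zeta(x)\,G_x(a(\zeta)w(s_x)),
\]
with $d_\zeta=0$ where $d=0$. The function $\Phi$ is bounded and analytic, and $\Phi(0)=\|c\|_{\bq}$.

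For almost every boundary point $\zeta$ there is $m\ge j_0$ such that $\zeta\in\Gamma_j$ exactly when $j>m$. At such a point $|d_\zeta|=\prod_{j\le m}\mu_j^{1/p'}\prod_{j>m}\mu_j^{1/2}$, which has norm one in $\ell^{p'}(\Sigma_m;\ell^2)$. By \eqref{eq:endpoint} and \eqref{eq:outer},
\[
 |\Phi(\zeta)|\le C2^{\tau(q_1)+\dots+\tau(q_n)}.
\]
The maximum principle gives the same bound for $\Phi(0)$.
\end{proof}

\section{Moments of products with prescribed numbers of prime factors}\label{sec:moments}

We now introduce the weights used in both constructions. Choose integers $n\ge\ell_0>\ell_1>\dots>\ell_B=0$. For $1\le b\le B$ let
\[
 \mathcal R_b=\{r:2^{\ell_b}<\log r\le2^{\ell_{b-1}}\},\qquad
 v_b=\sum_{r\in\mathcal R_b}\frac1r=(\ell_{b-1}-\ell_b)\log2+O(1).
\]
Note that the primes become smaller as $b$ increases. Given probability distributions $\pi_b$ on the integers $0\le N\le v_b$, put
\begin{equation}\label{eq:E}
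 \varphi_b(Z)=\sum_N\pi_b(N)\Big(\frac Z{v_b}\Big)^N,\qquad
 E(s)=\prod_{b=1}^B\varphi_b\Big(\sum_{r\in\mathcal R_b}r^{-1/2-s}\Big).
\end{equation}
The Dirichlet polynomial $E$ has nonnegative coefficients, $E(\half)=1$, and its terms $m^{-s}$ satisfy $\log m\le\sum_bv_b2^{\ell_{b-1}}$. Let $E_t$ be the Bohr lift of $E(s-it)$, so that
\[
 E_t=\prod_b\varphi_b(Z_b(t)),\qquad Z_b(t)=\sum_{r\in\mathcal R_b}r^{-1/2+it}z_r .
\]
The estimate below involves the numbers
\[
 \alpha_b=\sum_N\pi_b(N)^2\frac{N!}{v_b^N},\qquad
 \beta_b=\sum_N\pi_b(N)^2\frac{N!\,k^N}{v_b^N},
\]
and, for $h\colon\Sigma_n\to[0,\infty)$, the norms $H_\ell=\big(\sum_{y\in\Sigma_\ell}(\sum_{x\succeq y}h(x))^k\big)^{1/k}$.

\begin{proposition}[Moment bound]\label{prop:moment}
There is $C=C(p)$ such that, for $1\le a\le B$,
\begin{equation}\label{eq:moment}
 \Big\|\E\Big(\sum_xh(x)|E_{t_x}|^2\;\Big|\;\F_{\ell_{a-1}}\Big)\Big\|_k
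 \le\sum_{b=a}^BC^bH_{\ell_b}\prod_{i<b}\alpha_i\prod_{i\ge b}\beta_i .
\end{equation}
\end{proposition}

For $a=1$ the conditioning has no effect. We first prove two comparison lemmas. All Gaussian variables below are complex, centered, and circularly symmetric.

\begin{lemma}[Gaussian domination]\label{lem:gauss}
Let $q\ge2$, and let $G$ be a Hilbert-space-valued analytic polynomial. Then $\E\|G\|^q$ does not decrease when the $z_r$ are replaced by independent Gaussian variables of variance one.
\end{lemma}

\begin{proof}
As for \eqref{eq:CG}, we may assume that $G$ is scalar. By conditioning, we may assume that it has one variable. Let $M(u)$ be the mean of $|G|^q$ on the circle of radius $\sqrt u$. By Green's formula, $M'(u)$ is $q^2/4$ times the area mean of $|G|^{q-2}|G'|^2$ over the corresponding disc. This function is subharmonic, so $M$ is convex. Jensen's inequality gives $M(1)\le\E M(|Z|^2)$ for a Gaussian $Z$ of variance one.
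\end{proof}

\begin{lemma}[Finite range of dependence]\label{lem:range}
Suppose that the $z_r$ are Gaussian as above. There is a Gaussian process $Z''$, independent of them, such that $Z'=Z_b+Z''$ has variance at most $v_b+C$, and $Z'(t)$ and $Z'(t')$ are uncorrelated whenever $2^{-\ell_b}\le|t-t'|\le1$.
\end{lemma}

\begin{proof}
Put $U=2^{\ell_b}$, $V=2^{\ell_{b-1}}$, and $\mathfrak m=\sum_{r\in\mathcal R_b}r^{-1}\delta_{\log r}$. The covariance of $Z_b$ is $\widehat{\mathfrak m}(t-t')$, where $\widehat{\mathfrak m}(t)=\int e^{it\xi}d\mathfrak m(\xi)$. Fix a real even Schwartz function $\chi$ with $\widehat\chi=1$ on $[-1,1]$. We claim that
\begin{equation}\label{eq:majorant}
 \mathfrak m*\chi(\xi)\le\frac{\one_{[U,V]}(\xi)}\xi+\frac{CU}{U^2+\xi^2}+\frac{CV}{V^2+\xi^2}.
\end{equation}
We use the inequality $y(1+|\xi-y|)\ge\max(y,|\xi|)$, valid for $y\ge1$. By partial summation in \eqref{eq:mertens}, $\mathfrak m*\chi(\xi)$ differs from $\int_U^V\chi(\xi-y)\,dy/y$ by $O((U^2+\xi^2)^{-1})$. This integral differs from $\one_{[U,V]}(\xi)/\xi$ by a term of the same size and by edge terms $O(W^{-1}(1+|\xi-W|)^{-2})$, $W\in\{U,V\}$. The edge terms are $O(W/(W^2+\xi^2))$, which proves \eqref{eq:majorant}.

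For each bounded interval $I$, Selberg's construction \cite{Vaa} gives a majorant of $\one_I$ with integral $|I|+2\pi U$ whose Fourier transform vanishes outside $(-1/U,1/U)$. Each of the three terms on the right of \eqref{eq:majorant} has maximum $O(1/U)$, and its superlevel sets are intervals. Majorize these sets and integrate over the levels. We obtain $\phi\ge\mathfrak m*\chi$ with $\widehat\phi=0$ outside $(-1/U,1/U)$ and
\[
 \int\phi\le\log(V/U)+C\le v_b+C' .
\]
Let $Z''$ be stationary with spectral density $\phi-\mathfrak m*\chi\ge0$. For $|t-t'|\le1$, the covariance of $Z'$ is $\widehat\phi(t-t')$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:moment}]
We use two known inequalities. If $Z$ is Gaussian with variance $v$, Janson's hypercontractivity theorem \cite{Jan} gives
\[
 \Big\|\sum a_NZ^N\Big\|_p^2\le\sum|a_N|^2N!\,(kv)^N .
\]
If $Y_y\ge0$ are independent, Rosenthal's inequality \cite{Ros} gives
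\[
 \E\Big(\sum Y_y\Big)^k\le C\Big(\sum\E Y_y\Big)^k+C\sum\E Y_y^k .
\]
Take the $z_r$ Gaussian, so that $\|\varphi_b(Z_b(t))\|_2^2=\alpha_b$ and $\|\varphi_b(Z_b(t))\|_p^2\le\beta_b$. Set
\[
 M_b=\Big\|\sum_xh(x)\prod_{i\ge b}|\varphi_i(Z_i(t_x))|^2\Big\|_k .
\]
By Lemma~\ref{lem:gauss}, used with $q=2$ and $q=p$, the left side of \eqref{eq:moment} is at most $M_a\prod_{i<a}\alpha_i$. Minkowski's inequality gives $M_B\le H_0\beta_B$. It therefore suffices to show that
\begin{equation}\label{eq:recursion}
 M_b\le C\alpha_bM_{b+1}+CH_{\ell_b}\prod_{i\ge b}\beta_i,\qquad b<B.
\end{equation}

The $k$-th power of the sum defining $M_b$ is plurisubharmonic in the vector $(Z_b(t_x))_x$. Since $Z''$ is circularly symmetric, replacing $Z_b$ by the process $Z'$ of Lemma~\ref{lem:range} cannot decrease $M_b$. Because $N\le v_b$, this replacement multiplies the bounds $\alpha_b$ and $\beta_b$ by at most $(1+C/v_b)^{v_b}\le e^C$.

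For $y\in\Sigma_{\ell_b}$, let $Y_y$ be the part of the new sum with $x\succeq y$. Given the processes $Z_i$ with $i>b$, the variables $Y_y$ with a fixed last digit of $y$ are independent. The sum of their conditional means has $L^k$ norm at most $C\alpha_bM_{b+1}$. Also, Minkowski's inequality gives $\|Y_y\|_k\le C\sum_{x\succeq y}h(x)\prod_{i\ge b}\beta_i$. Applying Rosenthal's inequality conditionally to each of the two families proves \eqref{eq:recursion}.
\end{proof}

\section{From wave packets to Dirichlet polynomials}\label{sec:lift}

\subsection{The lifting}

For $a\ge a_0$, give all primes in $[a^3,(a+1)^3)$ the same weight $\lambda_r$, chosen so that their total weight is $3\log(1+1/a)$. Then $\lambda_r\asymp(\log r)/r$. If $\Delta=[3\log a,3\log(a+1))$ and $u\in C^1$, then
\begin{equation}\label{eq:quad}
 \Big|\sum_{\log r\in\Delta}\lambda_ru(\log r)-\int_\Delta u\Big|\le C\int_\Delta e^{-\xi/3}|u'(\xi)|\,d\xi .
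\end{equation}
Discretizing a Laplace transform is the method of \cite{OSe,Seip}. Here we do it over the primes, separately for each cofactor $m$.

Write $\Lap\phi(w)=\int\phi(\xi)e^{-w\xi}d\xi$, and fix $A\ge4$. A \emph{packet sum of level $n$} is a function
\begin{equation}\label{eq:packet}
 g(s)=\sum_{x\in\Sigma_n}c(x)\,\Lap\phi_x\big(2^n(s-\half-it_x)\big),
\end{equation}
where each $\phi_x$ is supported in $[1,A]$ and $\|\phi_x\|_{C^2(\R)}\le A$.

\begin{proposition}[Lifting]\label{prop:lift}
Let $n$ be large and let $g$ be as in \eqref{eq:packet}. Let $E=\sum e_mm^{-s}$ be as in \eqref{eq:E}, with $\log m\le2^{n-2}$ for all its terms. There is a Dirichlet polynomial $f$, depending linearly on $c$, such that
\begin{equation}\label{eq:error}
 |f(s)-g(s)|\le C_A(1+|s|)\,e^{-2^n/12}\sum_x|c(x)|,\qquad\sigma\ge\frac12-\frac1{12A}.
\end{equation}
Its Bohr lift is $\sum z_rF_r$, where $2^{n-1}<\log r\le A2^n$ and each $F_r$ is $\F_{n-2}$-measurable. For every $j\ge0$,
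\begin{equation}\label{eq:liftnorm}
 \Big\|\E\Big(\sum_r|F_r|^2\;\Big|\;\F_j\Big)\Big\|_k\le C_A\Big\|\E\Big(\sum_x|c(x)|^2|E_{t_x}|^2\;\Big|\;\F_j\Big)\Big\|_k .
\end{equation}
\end{proposition}

\begin{proof}
We have $g(s)=\int\widetilde g(\xi)e^{(1/2-s)\xi}d\xi$, where $\widetilde g(\xi)=2^{-n}\sum_xc(x)\phi_x(2^{-n}\xi)e^{it_x\xi}$. Define
\[
 f(s)=\sum_m\frac{e_m}{\sqrt m}\sum_r\lambda_r\,\widetilde g(\log mr)\,(mr)^{1/2-s}.
\]
Only primes with $2^{n-1}<\log r\le A2^n$ occur. For each $m$, \eqref{eq:quad} compares the inner sum with $g(s)$. In the error, the factor $e^{-\xi/3}$ is at most $e^{-2^n/6}$, while $|e^{(1/2-s)\xi}|\le e^{2^n/12}$ on the support of $\widetilde g$. Also $\int(|\widetilde g|+|\widetilde g'|)\le C_A\sum|c(x)|$. Since $e_m\ge0$ and $\sum e_m/\sqrt m=1$, we obtain \eqref{eq:error}.

Next write $\phi_x(y)=\int\check\phi_x(u)e^{iuy}du$, where $|\check\phi_x(u)|\le C_A(1+u^2)^{-1}$. Then
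\[
 F_r=2^{-n}\lambda_r\sqrt r\int r^{i2^{-n}u}\sum_xc(x)\check\phi_x(u)\,r^{it_x}E_{t_x+2^{-n}u}\,du .
\]
Here $2^{-2n}\lambda_r^2r\le C_A/r$. The Cauchy--Schwarz inequality in $u$ and Lemma~\ref{lem:sampling} give
\[
 \sum_r|F_r|^2\le C_A\int\sum_x|c(x)|^2|E_{t_x+2^{-n}u}|^2\,\frac{du}{1+u^2}.
\]
A common shift of the $t_x$ is a rotation of the torus. It preserves Haar measure and each $\F_j$, so Minkowski's inequality proves \eqref{eq:liftnorm}.
\end{proof}

\subsection{Optimizing the numbers of prime factors}

We can now match Proposition~\ref{prop:eval} from the other side.

\begin{proposition}[Extension at one scale]\label{prop:one}
For large $n$ and every packet sum \eqref{eq:packet}, there is a Dirichlet polynomial $f$ that satisfies \eqref{eq:error} and
\[
 \|f\|_p\le C_A\exp\big(C\sqrt{n\log n}\big)\|c\|_{X_n}.
\]
\end{proposition}

\begin{proof}
Let $K=\lceil\sqrt{n\log n}\rceil$, $B=\lfloor n/K\rfloor-1$, and $\ell_b=(B-b)K$. Then $n-2K<\ell_0\le n-K$, so every polynomial \eqref{eq:E} is short enough for Proposition~\ref{prop:lift}. In this proof, $P\lessapprox Q$ means $P\le C_A2^{CK}Q$. Note that $(CK)^B\lessapprox1$.

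\emph{Step 1: uniform pieces.} We use the familiar decomposition of a tree into uniform subtrees; compare \cite{Bou}. The function $\widetilde c=|c|+2^{-n}\max|c|$ satisfies $\|\widetilde c\|_{X_n}\le2\|c\|_{X_n}$. Partition $\Sigma_n$ according to the dyadic size of $\widetilde c$ and the last $n-\ell_0$ digits.

Then refine the partition for $b=1,\dots,B$ in turn. Given a piece $U$ and $y\in\Sigma_{\ell_b}$, count the extensions of $y$ in $\Sigma_{\ell_{b-1}}$ with which some element of $U$ begins. Sort the elements of $U$ by the dyadic size of this count at their initial segment. This keeps whole subtrees together, so it does not disturb the earlier counts.

We end with $\lessapprox1$ pieces. On each piece $U$, the function $\widetilde c$ is comparable to a constant $c_U$, and all nonzero counts at stage $b$ lie in one interval $[2^{d_b},2^{d_b+1})$, with $0\le d_b\le K$. It suffices to lift $c\one_U$ with norm $\lessapprox c_U\|\one_U\|_{X_n}$.

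\emph{Step 2: the cost of a weight.} For $h=|c|^2\one_U$ we have
\[
 H_{\ell_b}\lessapprox c_U^2\,2^{\sum_{i<b}d_i+\sum_{i\ge b}d_i/k}.
\]
Given $\mathbf y\in[1/k,1]^B$, let $\pi_i$ be the point mass at $\lfloor y_iv_i\rfloor$. By Stirling's formula,
\[
 \alpha_i\le CK\,2^{K(y_i\log y_i-y_i)},\qquad\beta_i\le CK\,2^{K(y_i\log y_i-y_i+y_i\log k)}.
\]
Combining \eqref{eq:Burk}, \eqref{eq:liftnorm}, and \eqref{eq:moment}, we see that the lift $f_U$ of $c\one_U$ satisfies $\|f_U\|_p^2\lessapprox c_U^2\max_b2^{\Psi_b(\mathbf y)}$, where
\[
 \Psi_b(\mathbf y)=K\sum_i(y_i\log y_i-y_i)+\sum_{i<b}d_i+\sum_{i\ge b}\Big(\frac{d_i}k+Ky_i\log k\Big).
\]

\emph{Step 3: minimax.} Each $\Psi_b$ is convex. By the minimax theorem there is a probability vector $(\mu_b)$ such that
\[
 \min_{\mathbf y}\max_b\Psi_b(\mathbf y)=\min_{\mathbf y}\sum_b\mu_b\Psi_b(\mathbf y).
\]
Put $\omega_i=\sum_{b>i}\mu_b$, and let $q^{(i)}$ correspond to $\omega_i$ in \eqref{eq:tau}. In the last sum, the coefficient of $d_i$ is $\omega_i+(1-\omega_i)/k=2/q^{(i)}$. The terms containing $y_i$ are
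\[
 K\big(y_i\log y_i-y_i+(1-\omega_i)y_i\log k\big).
\]
Their minimum is attained at $y_i=k^{\omega_i-1}$ and equals $-Kk^{\omega_i-1}=-2K\tau(q^{(i)})$. Thus
\begin{equation}\label{eq:minimax}
 \min_{\mathbf y}\max_b\Psi_b(\mathbf y)=2\sum_i\Big(\frac{d_i}{q^{(i)}}-K\tau(q^{(i)})\Big).
\end{equation}
Set $q_j=q^{(i)}$ for $\ell_i<j\le\ell_{i-1}$, and $q_j=2$ for $j>\ell_0$. Since $\omega_i$ is nonincreasing in $i$, this is a profile. Moreover $\|\one_U\|_{\bq}\ge2^{\sum d_i/q^{(i)}}$. Hence \eqref{eq:minimax} is at most $2\log_2\|\one_U\|_{X_n}+2K$, as required.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

\subsection{Necessity}

\begin{proof}[Proof of Theorem~\ref{thm:trace}(a)]
By density we may take $f$ to be a Dirichlet polynomial. Write its lift as in \eqref{eq:Burk}, and let $f_j$ have the lift $\sum_{r\in\mathcal I_j}z_rF_r$. Put $\varepsilon_j=\|(\sum_{r\in\mathcal I_j}|F_r|^2)^{1/2}\|_p$. Since $p\ge2$, \eqref{eq:Burk} gives $\sum_j\varepsilon_j^p\lesssim\|f\|_p^p$.

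Let $\sigma_0=\Ree s_0\ge\half-2^{-j-2}$. For $x\in\Sigma_j$ put $G_x=\sum_{r\in\mathcal I_j}r^{-s_0-it_x}F_r$, so that $f_j(s_0+it_x)=G_x(w(s_0+it_x))$. The dual form of Lemma~\ref{lem:sampling} gives $\sum_x|G_x|^2\lesssim\sum_{r\in\mathcal I_j}r^{1-2\sigma_0}|F_r|^2$. By Proposition~\ref{prop:eval},
\begin{equation}\label{eq:fj}
 \big\|(f_j(s_0+it_x))_{x\in\Sigma_j}\big\|_{X_j}\lesssim\exp\big(-(\sigma_0-\half)2^{j-2}\big)\,\varepsilon_j .
\end{equation}

Fix $n$ and $\theta$, and let $m=\min(j,n)$. Let $\Gamma$ be the boundary of the $2^{-m-2}$-neighborhood of $Q_n(\theta)$. Its length is $O(2^{-m})$. Cauchy's formula gives, for $x\in\Sigma_n$,
\[
 2^{-n}\sup_{Q_n(\theta+t_x)}|f_j'|\lesssim2^{2m-n}\int_\Gamma|f_j(s_0+it_x)|\,|ds_0| .
\]
On $\Gamma$ we have $\sigma_0\ge\half-2^{-j-2}$ if $j\le n$, and $\sigma_0\ge\half+2^{-n-1}$ if $j>n$. So \eqref{eq:levels} and \eqref{eq:fj} yield
\[
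 [f_j]_{n,\R}\lesssim
 \begin{cases}
 2^{-(n-j)/p}\,\varepsilon_j,&j\le n,\\
 2^{(j-n)/2}\exp(-2^{j-n-3})\,\varepsilon_j,&j>n.
 \end{cases}
\]
Sum over $j$ and apply Young's inequality.
\end{proof}

\subsection{Sufficiency}

For $h\in L^2(\R)$, regarded as a function on the critical line, let $h_+\in H^2(\C_{1/2})$ be its Riesz projection. Then $h-h_+$ is the boundary function of an $H^2$ function in the left half-plane. Morera's theorem therefore gives the following fact:
\begin{itemize}
\item[$(*)$] If $g$ is analytic in $\C_{1/2}$ and $g(\sigma+i\,\cdot)\to h$ in $L^2(J)$ as $\sigma\downarrow\half$, then $g-h_+$ continues analytically across $\half+iJ$.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:trace}(b)]
Fix intervals $J'\Subset J_1\Subset J_2\Subset J_3\Subset J$.

\emph{Step 1: reduction to $H^2$.} The profile $(2,\dots,2)$ shows that $g(\sigma+i\,\cdot)$ varies by $O([g]_{n,J})$ in $L^2(J)$ while $2^{-n}\le\sigma-\half\le2^{1-n}$. Hence it has a limit $h\in L^2(J)$, which we extend by zero. By $(*)$, we have $[g-h_+]_{n,J_3}=O(2^{-n/2})$. Replacing $g$ by $h_+$, we may assume that the hypothesis holds on $J_3$ and that
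\[
 g(s)=\int_0^\infty\widetilde g(\xi)e^{(1/2-s)\xi}d\xi,\qquad\widetilde g\in L^2 .
\]

\emph{Step 2: wave packets.} Choose $\eta\in C_c^\infty((1,4))$ with $\sum_{n\in\Z}\eta(2^{-n}\xi)=1$ for $\xi>0$. Choose $\phi\in C_c^\infty((1,4))$ equal to $1$ on the support of $\eta$. Let $g_n$ correspond to $\eta(2^{-n}\xi)\widetilde g(\xi)$. Expanding this function in a Fourier series on $[0,2\pi2^n]$ gives
\begin{equation}\label{eq:expansion}
 g_n(s)=\frac1{2\pi}\sum_{t\in2^{-n}\Z}g_n(\half+it)\,\Lap\phi\big(2^n(s-\half-it)\big).
\end{equation}
Let $g_n^*$ be the part of this sum with $t\in J_2$. It is a sum of boundedly many vertical translates of packet sums, with a fixed $A$.

To bound its coefficients, put $u_n(t)=2^{-n}g'(\half+2^{-n}+it)$. Since $\widetilde g\in L^2$, we have $|u_n|\lesssim2^{n/2}$. Also
\[
 g_n(\half+it)=\int u_n(t-2^{-n}y)\rho(y)\,dy,
\]
where $\rho$ is the Schwartz function with $\widehat\rho(\xi)=-\eta(\xi)e^\xi/\xi$. Split the integral at $|y|=2^n\operatorname{dist}(J_2,\R\setminus J_3)$. It follows that the coefficients of each packet sum have $X_n$ norm $O([g]_{n,J_3}+2^{-n})$.

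Apply Proposition~\ref{prop:one} for $n\ge n_1$, with $n_1$ large. We obtain Dirichlet polynomials $f_n$ with $\sum\|f_n\|_p<\infty$. By \eqref{eq:error}, the series $\sum(f_n-g_n^*)$ converges locally uniformly for $\sigma>\half-1/(12A)$. Let $f=\sum f_n\in\HD^p$.

\emph{Step 3: the smooth remainder.} The function $g-\sum_{n\ge n_1}g_n$ is entire. The coefficients in \eqref{eq:expansion} are $O(2^{n/2})$, and all derivatives of $\Lap\phi$ decay rapidly in the closed right half-plane. Therefore $\sum(g_n-g_n^*)$ converges uniformly, with all derivatives, for $\sigma\ge\half$ and $t\in J_1$. So $g-f$ is $C^\infty$ up to $\half+iJ_1$.

Take $h\in C_c^\infty(\R)$ equal to the boundary values of $g-f$ on $J'$. By $(*)$, it remains to match $h_+$. Up to an entire function, $h_+(s)=\int\widetilde h(\xi)e^{(1/2-s)\xi}d\xi$, where $\widetilde h$ is a Schwartz function vanishing for $\xi\le3\log a_0$. The series
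\[
 f^*(s)=\sum_r\lambda_r\widetilde h(\log r)\,r^{1/2-s}
\]
has square-summable coefficients, so $f^*\in\HD^p$ by \eqref{eq:Burk}. Summing \eqref{eq:quad} over the intervals $\Delta$ shows that $f^*-h_+$ continues analytically to $\sigma>1/6$. Thus $f+f^*-g$ continues across $\half+iJ'$.
\end{proof}

\subsection{Consequences}\label{sec:conseq}

\begin{proof}[Proof of Corollary~\ref{cor:range}]
The first assertion follows from Theorem~\ref{thm:trace}(a), because a function with bounded derivative contributes $O(2^{-n/2})$ to $[\,\cdot\,]_{n,J'}$.

For the second we may assume $2<p_1<p$. We indicate the exponent by a subscript on $\tau$ and $\gamma$. We have
\[
 \tau_p(q)=\tfrac12\exp\big(-\Lambda_p(\tfrac12-\tfrac1q)\big),\qquad\Lambda_p=\frac{\log(p/2)}{1/2-1/p},
\]
and $\Lambda_p$ increases strictly with $p$. Let $\gamma_{p_1}$ attain its maximum at $q^*\in(2,p_1)$. Then $\gamma_p\ge\gamma_{p_1}+\varepsilon$ on $[q^*,p_1]$ for some $\varepsilon>0$.

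Use the form of \eqref{eq:X} with averages and weights $2^{\sum\gamma(q_j)}$. In a profile for $p_1$, replacing each $q_j$ by $\max(q_j,q^*)$ decreases neither the norm nor the weight. Hence the $X_n$ norm for $p_1$ is at most $2^{-\varepsilon n}$ times the $X_n$ norm for $p$. Now apply Theorem~\ref{thm:trace}(b) with exponent $p_1$.
\end{proof}

We also record why part (a) contains \eqref{eq:LEP}. On $[\theta,\theta+1)$ with its dyadic filtration $(\mathscr G_n)$, let $Y_n$ be the step function with values $c_{n,\theta}(x)$ formed from $f$. Fix $q\in(2,p)$. The profiles $(p,\dots,p,q,\dots,q)$ give
\[
 \|\E(Y_n\mid\mathscr G_m)\|_p\le2^{-\gamma(q)(n-m)}[f]_{n,\R}.
\]
By Lemma~\ref{lem:sum}, $\|\sum Y_n\|_p\lesssim\|f\|_p$. Finally, $|f(\half+it)|\le|f(\frac32+it)|+\sum_nY_n(t)$.

\section{Interpolating sequences and the critical density}\label{sec:interp}

This section proves Theorem~\ref{thm:interp}. Note that $\kappa_p=(\log k)/(k-1)<1$. Constants may now depend on $S$.

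\subsection{Necessity of the density condition}

Let $S$ be interpolating. By the closed graph and open mapping theorems, each $c\in\ell^p_S$ is interpolated by some $f$ with $\|f\|_p\lesssim\|c\|$. If $c$ is the indicator of $\nu$, then $\|f\|_p\lesssim\delta_\nu^{1/p}$, and so $|f'(s)|\lesssim1/\delta_\nu$ for $|s-s_\nu|\le\delta_\nu/2$. Hence $S$ is separated.

Suppose that $D=D(S)>\kappa_p$, and fix $d$ with $\kappa_p<d<D\le1$. In the notation of \eqref{eq:tau}, $\tau(q)-1/p=(k^\omega-1)/p$ and $1/q-1/p=\omega(k-1)/p$. Taking $\omega$ small, we can therefore fix $q$ with
\begin{equation}\label{eq:choice}
 \tau(q)-\frac1p<d\Big(\frac1q-\frac1p\Big).
\end{equation}

Let $\varepsilon>0$ be small. For arbitrarily large $u$ there are $n>u$ and $\theta$ such that, with $m=n-u$, at least $2^{(D-\varepsilon)u}$ points of level $n$ have $\theta_\nu\in[\theta,\theta+2^{-m})$. List them in order of $\theta_\nu$ and keep every $\lceil2^{(D-d)u}\rceil$-th one. From these retain a set $S_0$ of $M\asymp2^{(d-\varepsilon)u}$ points. For $1\le i\le u$, the number of points of $S_0$ with $\theta_\nu$ in a half-open interval of length $2^{-m-i}$ is at most
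\begin{equation}\label{eq:mult}
 1+C2^{(D+\varepsilon)(u-i)-(D-d)u}\lesssim2^{d(u-i)+\varepsilon u}.
\end{equation}

Take $f$ with $f=1$ on $S_0$ and $\|f\|_p\lesssim(M2^{-n})^{1/p}$. On the line $\sigma=\half+2^{-m}$ we have $|f|\lesssim(M2^{-u})^{1/p}$, so $|f|\le1/2$ there when $u$ is large. Integrate $f'$ horizontally from this line to each point of $S_0$, and take the $\ell^q(S_0)$ norm. Each path meets one box of each level $m+i$, $1\le i\le u$.

Apply Theorem~\ref{thm:trace}(a) to the profile consisting of $m$ entries $p$ followed by $i$ entries $q$. It shows that the $\ell^q$ norm of $c_{m+i,\theta}$ over the boxes above $[\theta,\theta+2^{-m})$ is $\lesssim2^{m/p+\tau(q)i}\|f\|_p$. Together with \eqref{eq:mult}, this gives
\[
 M^{1/q}\lesssim\sum_{i=1}^u2^{(d(u-i)+\varepsilon u)/q}\,2^{\tau(q)i}\,(M2^{-u})^{1/p}.
\]
Consequently,
\[
 1\lesssim u\,2^{\varepsilon u}\max_{0\le i\le u}2^{(\tau(q)-d/q)i-(1-d)u/p}.
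\]
The last exponent is linear in $i$. At $i=0$ it is a fixed negative multiple of $u$, and by \eqref{eq:choice} the same holds at $i=u$. For small $\varepsilon$ and large $u$ this is a contradiction. So $D(S)\le\kappa_p$.

\subsection{Lifting sparse packet sums without loss}

\begin{lemma}\label{lem:sparse}
Let $0<d<\kappa_p$, and let $n$ be large. Suppose that, for each $\ell\le n$, every $y\in\Sigma_\ell$ has at most $C_02^{d(n-\ell)}$ extensions in the support of $c$. Then the polynomial $E$ in Proposition~\ref{prop:lift} can be chosen, independently of $c$, so that
\[
 \Big\|\E\Big(\sum_r|F_r|^2\;\Big|\;\F_m\Big)\Big\|_k\le C2^{-\eta(n-m)}\Big(2^{-n}\sum_x|c(x)|^p\Big)^{2/p},\qquad1\le m\le n .
\]
Here $\eta>0$ and $C$ depend only on $p$, $d$, $A$, and $C_0$.
\end{lemma}

\begin{proof}
The condition $d<\kappa_p$ says that $d(1-1/k)<(\log k)/k$. Choose $0<\varepsilon<1-1/k$ such that
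\[
 2\eta:=(1/k-\varepsilon)\log k-d(1-1/k)>0 .
\]
Let $K$ be a large constant and put $\ell_0=n-K$. Take the gaps $\ell_{b-1}-\ell_b$ equal to $K+b$ for $b<B$, with $B$ chosen so that the last gap lies between $K+B$ and $2(K+B)$. For large $K$, the polynomial \eqref{eq:E} is short enough for Proposition~\ref{prop:lift}.

Let $\pi_b$ be the Poisson distribution of mean $v_b/k$, conditioned on the event $|N-v_b/k|\le\varepsilon v_b$. By Chernoff's bound, the probability $\rho_b$ of this event is at least $1-2e^{-c_1v_b}$ for some $c_1>0$. So $\prod\rho_b\ge1/2$ if $K$ is large. Directly from the definitions,
\[
 \beta_b=e^{-v_b/k}/\rho_b,\qquad\alpha_b\le k^{-(1/k-\varepsilon)v_b}\beta_b .
\]
Put $u_b=n-\ell_b$. By \eqref{eq:mertens},
\[
 \prod_{i<b}\alpha_i\prod_{i\ge b}\beta_i\lesssim2^{-n/k}\,2^{-(1/k-\varepsilon)(\log k)u_{b-1}}.
\]
For $h=|c|^2$, H\"older's inequality gives $H_{\ell_b}\lesssim2^{d(1-1/k)u_b}\|c\|_{\ell^p}^2$. Both $b$ and $u_b-u_{b-1}$ are $O(\sqrt{u_b})$. Hence the $b$-th term in \eqref{eq:moment} is $\lesssim2^{-\eta u_b}2^{-n/k}\|c\|_{\ell^p}^2$.

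If $m\ge\ell_0$, use \eqref{eq:moment} with $a=1$. Otherwise choose $a$ with $\ell_a\le m<\ell_{a-1}$. Then $\F_m\subset\F_{\ell_{a-1}}$ and $u_a\ge n-m$. In both cases \eqref{eq:liftnorm} completes the proof.
\end{proof}

\subsection{Sufficiency of the density condition}

Let $S$ be separated, and fix $d$ with $D(S)<d<\kappa_p$. Then $\mathcal N_S(u)\lesssim2^{du}$. Since $d<1$, the masses $\delta_\nu$ at the points $s_\nu$ form a finite Carleson measure. By \eqref{eq:LEP} and Carleson's embedding theorem, applied to $f(s)/s$, the restriction map $\HD^p\to\ell^p_S$ is bounded. Moreover, the Blaschke product $\mathcal B_\nu$ of $\C_{1/2}$ with zeros $S\setminus\{s_\nu\}$ satisfies $|\mathcal B_\nu(s_\nu)|\gtrsim1$; see \cite[Chapter~VII, Theorem~1.1]{Gar}.

\emph{Step 1: packets that almost interpolate.} Fix a nonzero $\phi_0\ge0$ in $C_c^\infty((1,2))$. For $s_\nu$ of level $n$, use the variable $w=2^n(s-\half-i\theta_\nu)$. Let $g_\nu$ be the multiple of $\Lap\phi_0(w)\mathcal B_\nu(s)$ with $g_\nu(s_\nu)=1$. It vanishes at the other points of $S$, and $|g_\nu|\le C_j(1+|w|)^{-j}$ for every $j$. By the Paley--Wiener theorem, $g_\nu=\Lap\phi_\nu(w)$, where $\phi_\nu$ is supported in $[1,\infty)$. The functions $\phi_\nu$ and each of their derivatives are bounded uniformly in $\nu$.

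Let $\chi\in C_c^\infty((-1,1))$ equal $1$ on $[-1/2,1/2]$. For $R\ge4$, let $g_{\nu,R}$ correspond to $\phi_\nu(\xi)\chi(\xi/R)$. It is a vertical convolution of $g_\nu$ with a Schwartz kernel at scale $1/R$ in $w$. Thus $|g_{\nu,R}|\lesssim(1+|w|)^{-6}$, uniformly in $R$. We also have $|g_{\nu,R}-g_\nu|\lesssim e^{-R\Ree w/2}/\Ree w$. Taking a geometric mean,
\begin{equation}\label{eq:matrix}
 |g_{\nu,R}-g_\nu|\lesssim\epsilon_R(\Ree w)(1+|w|)^{-3},\qquad\epsilon_R(y)=\min(1,e^{-Ry/2}/y)^{1/2}.
\end{equation}

Consider the matrix $(g_{\nu,R}(s_\mu)-g_\nu(s_\mu))_{\mu,\nu}$ on the points of positive level. Let $T_u$ be the part in which the level of $s_\mu$ exceeds that of $s_\nu$ by $u\in\Z$. We first omit the factor $\epsilon_R$ in \eqref{eq:matrix}. For $u\ge0$, the sums over $\nu$ are $O(1)$ and the sums over $\mu$ are $O(2^{du})$. For $u<0$, both sums are $O(2^{-2|u|})$. Since $\delta_\mu/\delta_\nu\asymp2^{-u}$, Schur's test gives
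\[
 \|T_u\|_{\ell^p_S\to\ell^p_S}\lesssim\epsilon_R(2^{-u})\,2^{-(1-d)|u|/p}.
\]
By dominated convergence we can fix $R$ so that $\sum_u\|T_u\|\le1/4$.

\emph{Step 2: lifting.} Let $S_1$ consist of the points of level at least $n_1$, where $n_1$ is large, and let $c$ be finitely supported in $S_1$. Divide the points of each level $n$ into boundedly many classes. We require that, in each class, the $\theta_\nu$ lie in one interval $[j,j+1)$, $j\in\Z$, with at most one in each dyadic interval of length $2^{-n}$.

Moving $\theta_\nu$ to the left endpoint of its dyadic interval only multiplies $\phi_\nu$ by $e^{iy\xi}$, with $0\le y<1$. So the sum of $c_\nu g_{\nu,R}$ over a class is a translate of a packet sum, with $A$ independent of $n$. Lift these sums by Lemma~\ref{lem:sparse}, and let $f$ be the sum of all the lifts.

Let $Y_n$ be the sum of $\sum_r|F_r|^2$ over the classes of level $n$. It is $\F_n$-measurable, and each prime $r$ occurs as the largest prime for boundedly many $n$. By \eqref{eq:Burk} and Lemma~\ref{lem:sum},
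\[
 \|f\|_p^2\lesssim\Big\|\sum_nY_n\Big\|_k\lesssim\|c\|_{\ell^p_S}^2 .
\]
By \eqref{eq:error}, the restriction of $f-\sum c_\nu g_{\nu,R}$ to $S$ has norm at most $\|c\|/4$ if $n_1$ is large. Thus $c\mapsto f$ extends to a bounded linear map, and $c\mapsto f|_{S_1}$ is within $1/2$ of the identity. It follows that arbitrary data on $S_1$ can be interpolated.

\emph{Step 3: the remaining points.} The set $S\setminus S_1$ is finite. Hence the range of the restriction map has finite codimension in $\ell^p_S$, and so it is closed. Suppose that a bounded functional $c\mapsto\sum b_\nu c_\nu$ annihilates it. Then $\sum|b_\nu|<\infty$, because $\sum\delta_\nu<\infty$.

The function $\sum b_\nu e^{-\xi s_\nu}$ is entire of exponential type and vanishes at $\xi=\log m$ for all $m\ge1$. By Jensen's formula it vanishes identically. So the functional annihilates all polynomials in $s$. By Runge's theorem, it annihilates $\mathcal B_\mu(s+\varepsilon)$ for each $\varepsilon>0$. Letting $\varepsilon\downarrow0$ gives $b_\mu\mathcal B_\mu(s_\mu)=0$ for every $\mu$. Thus $b=0$, and $S$ is interpolating. This completes the proof of Theorem~\ref{thm:interp}. \qed

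\section*{Principal notation}

\begin{center}
\small
\begin{tabular}{@{}lll@{}}
\toprule
Notation&Meaning&Location\\
\midrule
$\tau(q),\ \gamma(q)$&Geometric mean and smoothness gain&\eqref{eq:tau}\\
$X_n,\ [g]_{n,J}$&Mixed norm and size of $g'$ at level $n$&\S1.2\\
$D(S),\ \kappa_p$&Upper density and critical density&\S1.2\\
$k,\ \F_m$&The number $p/2$ and the prime filtration&\S\ref{sec:prelim}\\
$E,\ \alpha_b,\ \beta_b$&Weight polynomial and its block moments&\S\ref{sec:moments}\\
$\lambda_r,\ \Lap\phi$&Quadrature weights and wave packets&\S\ref{sec:lift}\\
\bottomrule
\end{tabular}
\end{center}

\begin{thebibliography}{99}
\bibitem{AB} V. Andersson and O. F. Brevig, \emph{On the local embedding problem for $\mathscr H^p$}, arXiv:2612.30782.
\bibitem{Bay} F. Bayart, \emph{Hardy spaces of Dirichlet series and their composition operators}, Monatsh. Math. 136 (2002), 203--236.
\bibitem{BP} A. Benedek and R. Panzone, \emph{The space $L^p$, with mixed norm}, Duke Math. J. 28 (1961), 301--324.
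\bibitem{BBSS} A. Bondarenko, O. F. Brevig, E. Saksman, and K. Seip, \emph{Linear space properties of $H^p$ spaces of Dirichlet series}, Trans. Amer. Math. Soc. 372 (2019), 6677--6702.
\bibitem{Bou} J. Bourgain, \emph{The discretized sum-product and projection theorems}, J. Anal. Math. 112 (2010), 193--236.
\bibitem{BMT} R. de la Bret\`eche, M. Munsch, and G. Tenenbaum, \emph{Small G\'al sums and applications}, J. Lond. Math. Soc. 103 (2021), 336--352.
\bibitem{Bur} D. L. Burkholder, \emph{Distribution function inequalities for martingales}, Ann. Probab. 1 (1973), 19--42.
\bibitem{CFG} B. Chen, X. Fang, F. Guo, S. Hou, Y. Shao, and Q. Zhou, \emph{The local embedding problem for Hardy spaces of Dirichlet series}, arXiv:2609.11560.
\bibitem{CG} B. J. Cole and T. W. Gamelin, \emph{Representing measures and Hardy spaces for the infinite polydisk algebra}, Proc. London Math. Soc. 53 (1986), 112--142.
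\bibitem{Gar} J. B. Garnett, \emph{Bounded Analytic Functions}, Academic Press, 1981.
\bibitem{Gs} A. M. Garsia, \emph{Martingale Inequalities: Seminar Notes on Recent Progress}, Benjamin, 1973.
\bibitem{Har} A. J. Harper, \emph{Moments of random multiplicative functions, I}, Forum Math. Pi 8 (2020), e1.
\bibitem{HLS} H. Hedenmalm, P. Lindqvist, and K. Seip, \emph{A Hilbert space of Dirichlet series and systems of dilated functions in $L^2(0,1)$}, Duke Math. J. 86 (1997), 1--37.
\bibitem{Ing} A. E. Ingham, \emph{On the difference between consecutive primes}, Quart. J. Math. 8 (1937), 255--266.
\bibitem{Jan} S. Janson, \emph{On hypercontractivity for multipliers on orthogonal polynomials}, Ark. Mat. 21 (1983), 97--110.
\bibitem{MV} H. L. Montgomery and R. C. Vaughan, \emph{Multiplicative Number Theory I}, Cambridge University Press, 2007.
\bibitem{OSa} J.-F. Olsen and E. Saksman, \emph{On the boundary behaviour of the Hardy spaces of Dirichlet series and a frame bound estimate}, J. Reine Angew. Math. 663 (2012), 33--66.
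\bibitem{OSe} J.-F. Olsen and K. Seip, \emph{Local interpolation in Hilbert spaces of Dirichlet series}, Proc. Amer. Math. Soc. 136 (2008), 203--212.
\bibitem{Ros} H. P. Rosenthal, \emph{On the subspaces of $L^p$ $(p>2)$ spanned by sequences of independent random variables}, Israel J. Math. 8 (1970), 273--303.
\bibitem{SS} E. Saksman and K. Seip, \emph{Some open questions in analysis for Dirichlet series}, Contemp. Math. 679 (2016), 179--191.
\bibitem{Seip} K. Seip, \emph{Zeros of functions in Hilbert spaces of Dirichlet series}, Math. Z. 274 (2013), 1327--1339.
\bibitem{Vaa} J. D. Vaaler, \emph{Some extremal functions in Fourier analysis}, Bull. Amer. Math. Soc. 12 (1985), 183--216.
\end{thebibliography}

\end{document}
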